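# Skew Brownian motion on rough interfaces: equations with local time and uniform rectifiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $dX=dW+\beta(X)\,dL$ in $\mathbb R^d$, where $L$ is the symmetric local time of the unknown process on an Ahlfors regular set $\Sigma$ of codimension one. When $\Sigma$ is uniformly rectifiable and $\beta$ is a Lipschitz vector field of any size, we prove that solutions exist from every point if and only if the normal component of $\beta$ is at most one in absolute value. They are then unique in law. Conversely, if the equation with small constant $\beta$ has solutions with non-degenerate local time, then $\Sigma$ is uniformly rectifiable. On a purely unrectifiable set, the equation has no solution for almost every constant $\beta$.

**Keywords:** Skew Brownian motion; Local time; Measure-valued drift; Uniform rectifiability; Riesz transform.

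## 1 Introduction

### 1.1 Presentation

A particle diffusing in a discontinuous medium is pushed each time it meets an interface, and its equation contains a local time. In dimension one these equations are well understood. Harrison and Shepp [11] proved that $dX=dW+\beta\,dL^0(X)$ is solvable exactly when $|\beta|\le1$, and Le Gall [13] treated general drift measures. Simulation methods rest on this theory, for instance the exact algorithm of Étoré and Martinez [8]; see also the survey [15].

In higher dimension the geometry of the interface comes into play. Portenko [21] constructed diffusions with a membrane on a sufficiently smooth surface by means of layer potentials. Atar and Budhiraja [1] proved pathwise uniqueness for a hyperplane with an oblique Lipschitz field, and Étoré and Martinez [9] gave an Euler scheme for smooth transmission problems. Dirichlet forms allow more general interfaces [22, 25], but the form then dictates the direction of the push.

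General results on singular drifts do not settle the matter. A surface measure is critical for Brownian scaling, and it lies outside the Kato class of Bass and Chen [2]. Perturbative results for critical drifts require a smallness condition (see [12]).

In this paper we ask which sets can be the interface of a skew Brownian motion, and how large the skewness can be. We consider
$$X_t=X_0+W_t+\int_0^t\beta(X_s)\,dL_s, \tag{1}$$
where $L$ is the symmetric local time of $X$ on a set $\Sigma$ of dimension $d-1$. The relevant property of $\Sigma$ turns out to be uniform rectifiability, in the sense of David and Semmes [7]. It allows corners, edges, and sheets that cross or touch. On every such set we prove that the Harrison–Shepp condition, imposed on the normal component of $\beta$ alone, is necessary and sufficient. We also prove a converse, so that equation (1) characterises uniform rectifiability.

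The main idea is the following. The expected local time has a density on $\Sigma$, which solves a singular integral equation. The operator in this equation is neither small nor compact, but it is antisymmetric up to a weakly singular term. Calderón [3] used this structure for the oblique derivative problem in Lipschitz domains. We combine it with the positivity of occupation measures. This gives an $L^2$ bound for an arbitrary solution, hence uniqueness. It also gives a reverse Hölder inequality, in the spirit of Fabes and Stroock [10], which controls the local time from every starting point. Finally, positivity bounds a Riesz transform from below, and antisymmetry makes this bound two-sided. Rectifiability then follows from the theorems of Nazarov, Treil and Volberg [20] and of Nazarov, Tolsa and Volberg [18, 19].

### 1.2 Organisation of the paper

Section 2 contains the assumptions, the results, and the facts that we borrow from harmonic analysis. In Section 3 we compute the potentials of an arbitrary solution, and in Section 4 we estimate its local time. Existence and uniqueness are proved in Section 5. Section 6 deals with the necessity of rectifiability, and Section 7 with the questions left open.

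## 2 Exposition of the problem

### 2.1 The equation and first assumptions

Let $d\ge2$ and $m=d-1$, and let $\mathcal H$ be the $m$-dimensional Hausdorff measure. The following assumptions are always in force.

- The compact set $\Sigma\subset\mathbb R^d$ has positive diameter and is *Ahlfors regular*: $A^{-1}r^m\le\mathcal H(\Sigma\cap B(y,r))\le Ar^m$ for $y\in\Sigma$ and $0<r\le\operatorname{diam}\Sigma$.
- We set $\sigma=\theta\,\mathcal H|_\Sigma$, where the weight $\theta\ge0$ is bounded and Borel. The basic case is $\theta=1$.
- The field $\beta:\mathbb R^d\to\mathbb R^d$ is bounded and Lipschitz.

Such a set is Lebesgue-null and *porous*: every ball of radius $r$ contains a ball of radius $cr$ disjoint from $\Sigma$.

The set $\Sigma$ is *uniformly rectifiable* if there are $c,C>0$ such that, for all $y,r$ as above, a part of $\Sigma\cap B(y,r)$ of measure at least $cr^m$ is covered by a $C$-Lipschitz image of a ball of radius $r$ in $\mathbb R^m$. It then has a unit normal $\mathbf n$ almost everywhere, with an arbitrary Borel choice of sign, and we set
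$$q:=\theta\,\beta\cdot\mathbf n .$$
The set is *purely unrectifiable* if it meets every Lipschitz image of $\mathbb R^m$ in an $\mathcal H$-null set. The planar four-corner Cantor set is an example.

Fix a smooth radial probability density $\phi$ supported in the unit ball. For a measure or function $\eta$, we denote by $\eta_\varepsilon$ its convolution with $\varepsilon^{-d}\phi(\cdot/\varepsilon)$.

**Definition 1.** A *solution* is a continuous adapted triple $(X,W,L)$ on some filtered probability space with the following properties. The process $W$ is an $(\mathcal F_t)$-Brownian motion, $L$ is nondecreasing, $W_0=L_0=0$, and (1) holds. Moreover, for every $t$ and every bounded Borel function $g$,
$$\int_0^tg(X_s)\,dL_s=\lim_{\varepsilon\to0}\int_0^t(g\sigma)_\varepsilon(X_s)\,ds\quad\text{in probability}. \tag{2}$$

For a hyperplane and $\theta=1$, (2) defines the usual symmetric local time. No integrability or Markov property is required of a solution. We write $L^\varepsilon_t=\int_0^t\sigma_\varepsilon(X_s)ds$.

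By (2), $dL$ is carried by $\{X\in\Sigma\}$. By monotonicity for $g\ge0$, the convergence in (2) is locally uniform in $t$, in probability. So a solution remains a solution if we shift it at a finite stopping time $\tau$ and condition on an event of $\mathcal F_\tau$.

### 2.2 Main results

**Theorem 1.** *Let $\Sigma$ be uniformly rectifiable. There is a solution from every $x\in\mathbb R^d$ if and only if*
$$|q|\le1\qquad\sigma\text{-almost everywhere}.$$
*In that case the solution is unique in law from every starting point, including the points of $\Sigma$, and $X$ is strong Markov. For large $\lambda$, its $\lambda$-resolvent maps bounded Borel functions to Hölder continuous functions.*

In the next two theorems $\theta=1$ and $\beta$ is a constant vector, so that the equation is $X=X_0+W+\beta L$. We call $\beta$ *admissible* if there is $c>0$ with the following property. For all $y\in\Sigma$, $r\le\operatorname{diam}\Sigma$ and $x\in B(y,r)$, some solution started at $x$ satisfies
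$$\mathbb E L_\tau\ge cr,\qquad\tau=\text{exit time from }B(y,2r).$$
This is the order of magnitude of the Brownian local time on any Ahlfors regular set.

**Theorem 2.** *The following are equivalent:*

1. *$\Sigma$ is uniformly rectifiable;*
2. *every $\beta$ with $|\beta|\le1$ is admissible;*
3. *the admissible vectors span $\mathbb R^d$.*

*If $d=2$, they are also equivalent to the existence of one admissible $\beta\ne0$.*

**Theorem 3.** *Let $\Sigma$ be purely unrectifiable. For Lebesgue-almost every $\beta\in\mathbb R^d$, and for every $\beta\neq0$ if $d=2$, there is no solution, whatever the starting point.*

### 2.3 Some recalls on singular integrals

For a finite signed measure $\nu$ with total variation $\|\nu\|$, put $M\nu(z)=\sup_{r>0}r^{-m}|\nu|(B(z,r))$. A finite positive measure $\mu$ *has growth* if $M\mu$ is bounded. In that case $h\mapsto M(h\mu)$ is bounded on $L^2(\mu)$, and $\mu(M\nu>t)\le C\|\nu\|/t$.

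Let $k$ be an odd kernel with $|\nabla^jk(x)|\le C_j|x|^{-m-j}$ for all $j\ge0$. Put
$$T^\varepsilon\nu(z)=\int_{|z-y|>\varepsilon}k(z-y)\,\nu(dy),\qquad T_*\nu=\sup_{\varepsilon>0}|T^\varepsilon\nu| .$$
We say that $T$ is bounded on $L^2(\mu)$ if the maps $h\mapsto T^\varepsilon(h\mu)$ are uniformly bounded there. The bounds on $k$ give $|T^\varepsilon\nu-(k*\nu)_\varepsilon|\le CM\nu$. For a constant $\beta$, we denote by $R_\beta$ the operator with kernel $\beta\cdot x/|x|^d$. We use the following known results.

**(F1)** If $\mu$ has growth and $T$ is bounded on $L^2(\mu)$, then so is $h\mapsto T_*(h\mu)$. Moreover $\mu(T_*\nu>t)\le C\|\nu\|/t$ for all finite $\nu$ [23, Chapter 2].

**(F2)** If $\Sigma$ is uniformly rectifiable, every $T$ is bounded on $L^2(\mathcal H|_\Sigma)$, with a norm controlled by the $C_j$ [6, 7]. Let $G$ be the fundamental solution of $\lambda-\frac12\Delta$, $\lambda\ge0$, and let $\nu=h\mathcal H|_\Sigma$ with $h\in L^2$. For almost every $y\in\Sigma$ and all $\zeta$ with $\zeta\cdot\mathbf n(y)\ne0$,
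$$\lim_{\varepsilon\downarrow0}\nabla G*\nu(y+\varepsilon\zeta)=\mathrm{p.v.}\,\nabla G*\nu(y)-\operatorname{sgn}(\zeta\cdot\mathbf n(y))\,h(y)\,\mathbf n(y). \tag{3}$$
See [24] for $\lambda=0$. Changing $\lambda$ adds a weakly singular kernel, which produces no jump.

**(F3)** Let $\nu\geq0$ be finite with compact support. Suppose that $M\nu+T_*\nu\le\Lambda$ on a set $E$ with $\nu(E)\ge\delta\|\nu\|$. Then there is $F\subset E$ with $\nu(F)\ge c\|\nu\|$ such that $T$ has norm at most $C$ on $L^2(\nu|_F)$. The constants depend only on $\delta$, $\Lambda$ and the kernel. This is the theorem of [20]; see [23, Theorem 5.1], and [16, Section 4.1] for general antisymmetric kernels.

**(F4)** Suppose that every set $\Sigma\cap B(y,r)$, with $y\in\Sigma$ and $r\le\operatorname{diam}\Sigma$, contains a set $F$ with $\mathcal H(F)\ge cr^m$ such that $T$ has norm at most $C$ on $L^2(\mathcal H|_F)$. Then $T$ is bounded on $L^2(\mathcal H|_\Sigma)$ ([6], [23, Theorem 2.22]).

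**(F5)** If $\mathcal H(F)<\infty$ and all the $R_\beta$ are bounded on $L^2(\mathcal H|_F)$, then $F$ is rectifiable [14, 19]. If $F$ is also Ahlfors regular, it is uniformly rectifiable [17, 18]. When $d=2$, one vector $\beta\ne0$ is enough (see [4] and [5, Section 5]).

## 3 Computation of the potentials of a solution

In Sections 3 to 5, $\Sigma$ is uniformly rectifiable. Subsection 3.3 does not use this hypothesis.

### 3.1 Notations

For $\lambda\ge1$ let $G=G^\lambda=\int_0^\infty e^{-\lambda t}p_t\,dt$, where $p_t$ is the Brownian kernel. We denote by $\Gamma$ the Newtonian fundamental solution of $-\frac12\Delta$, equal to $\pi^{-1}\log(1/|x|)$ if $d=2$.

By scaling, and because $(|\cdot|^{-a})_\varepsilon\le C(|\cdot|+\varepsilon)^{-a}$ for $0<a<d$, we have for $\varepsilon\ge0$
$$|\nabla G_\varepsilon(x)|\le C(|x|+\varepsilon)^{-m},\qquad G_\varepsilon(x)+|x||\nabla G_\varepsilon(x)|\le C\lambda^{-1/4}|x|^{1/2-m}. \tag{4}$$
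The kernel $\nabla G$ satisfies the conditions of Subsection 2.3 uniformly in $\lambda$. We set
$$D\nu(z):=\int\beta(y)\cdot\nabla G(y-z)\,\nu(dy)=-G*\operatorname{div}(\beta\nu)(z).$$
Since $\nabla G_\varepsilon$ is odd,
$$\int(D\nu)_\varepsilon\,d\nu=\frac12\iint(\beta(y)-\beta(z))\cdot\nabla G_\varepsilon(y-z)\,\nu(dy)\nu(dz). \tag{5}$$
If $\mu$ has growth and bounded support, then (4), (5) and Schur's test give
$$\Big|\int(D(h\mu))_\varepsilon\,h\,d\mu\Big|\le C\lambda^{-1/4}\|h\|^2_{L^2(\mu)},\qquad\|G_\varepsilon*(h\mu)\|_{L^2(\mu)}\le C\lambda^{-1/4}\|h\|_{L^2(\mu)} . \tag{6}$$

### 3.2 An integral equation on the interface

We define two bounded operators on $L^2(\sigma)$:
$$Sh=G*(h\sigma),\qquad Kh(z)=\mathrm{p.v.}\int\beta(y)\cdot\nabla G(y-z)h(y)\,\sigma(dy).$$
The operator $S$ is nonnegative, because $G$ is a positive definite kernel.

**Lemma 1.** *Let $h\in L^2(\sigma)$. For $\sigma$-almost every $y$, the functions $\zeta\mapsto D(h\sigma)(y+\varepsilon\zeta)$ converge in $L^1(B(0,2))$, as $\varepsilon\to0$, to*
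$$Kh(y)+q(y)h(y)\operatorname{sgn}(\zeta\cdot\mathbf n(y)).$$
*Their norms are bounded by a function $h^\sharp(y)$ with $\|h^\sharp\|_{L^2(\sigma)}\le C\|h\|_{L^2(\sigma)}$, where $C$ does not depend on $\lambda$. In particular, $(D(h\sigma))_\varepsilon$ is dominated by $Ch^\sharp$ and tends to $Kh$ in $L^2(\sigma)$.*

*Proof.* Convergence for almost every $\zeta$ is (3). The part of the integral coming from outside $B(y,4\varepsilon)$ is bounded by $T_*(\beta h\sigma)(y)+CM(h\sigma)(y)$, where $T$ has kernel $\nabla G$. For $1<p<d/m$, Minkowski's inequality bounds the $L^p(B(0,2))$ norm of the remaining part by
$$C\varepsilon^{-m}\int_{\bar B(y,4\varepsilon)}|h|\,d\sigma\le CM(h\sigma)(y).$$
This gives uniform integrability in $\zeta$, and (F1) and (F2) give the bound on $h^\sharp$. The last assertion follows because $\phi$ is even. ∎

By (6) and Lemma 1, there is $\lambda_0$ such that $\langle(I-K)h,h\rangle\ge\frac12\|h\|^2$ for $\lambda\ge\lambda_0$. So $I-K$ is invertible, whatever the size of $\beta$. For $x\notin\Sigma$ we set
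$$f^x:=(I-K)^{-1}G(\cdot-x),\qquad\rho^x:=G(\cdot-x)+D(f^x\sigma). \tag{7}$$
By Lemma 1, $\rho^x_\varepsilon\to f^x$ in $L^2(\sigma)$.

### 3.3 Occupation measures

Let $(X,W,L)$ satisfy (1), and let $\eta$ be the law of $X_0$. Take $\lambda,\kappa\ge0$ and a stopping time $\tau$ such that $\tau$ and $L_\tau$ are integrable. With $Z_t=e^{-\lambda t-\kappa L_t}$, define the finite measures
$$\rho(g)=\mathbb E\int_0^\tau Z_tg(X_t)\,dt,\qquad\nu(g)=\mathbb E\int_0^\tau Z_tg(X_t)\,dL_t,\qquad\pi(g)=\mathbb E[Z_\tau g(X_\tau)].$$
Itô's formula gives, in the sense of distributions,
$$(\lambda-\tfrac12\Delta)\rho+\operatorname{div}(\beta\nu)+\kappa\nu=\eta-\pi. \tag{8}$$
For $\lambda\geq1$ it follows that $\rho=G*(\eta-\pi-\kappa\nu)+D\nu$, which is an integrable function. Letting $\tau\uparrow\infty$, we see that $\mathbb P(X_t\in\Sigma)=0$ for almost every $t$. Such times will be called *good*.

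Suppose now that $(X,W,L)$ is a solution. Choose $\varepsilon_k\to0$ so that $L^{\varepsilon_k}\to L$ locally uniformly, almost surely. The process $\sup_kL^{\varepsilon_k}$ is then finite and continuous, and
$$\tau_N:=N\wedge\inf\{t:\sup_kL_t^{\varepsilon_k}\ge N\}\uparrow\infty .$$
If $\tau\le\tau_N$, then (2) and bounded convergence give $\int g\rho_{\varepsilon_k}d\sigma\to\nu(g)$ for every bounded Borel $g$. Hence $\nu=f\sigma$ for some $f\geq0$, and $\rho_{\varepsilon_k}\to f$ weakly in $L^1(\sigma)$. Taking $g=f\wedge j$ and letting $j\to\infty$, we get
$$\int f^2\,d\sigma\le\liminf_k\int\rho_{\varepsilon_k}\,d\nu. \tag{9}$$

### 3.4 The potentials of an arbitrary solution

**Proposition 1.** *Let $\lambda\ge\lambda_0$ and $t\ge0$, and let $g$ be bounded and Borel. Every solution satisfies, almost surely on $\{X_t\notin\Sigma\}$,*
$$\begin{aligned}\mathbb E\Big[\int_t^\infty e^{-\lambda(s-t)}g(X_s)\,ds\,\Big|\,\mathcal F_t\Big]&=\int g\,\rho^{X_t}\,dy,\\ \mathbb E\Big[\int_t^\infty e^{-\lambda(s-t)}g(X_s)\,dL_s\,\Big|\,\mathcal F_t\Big]&=\int g\,f^{X_t}\,d\sigma .\end{aligned} \tag{10}$$

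*Proof.* By shifting and conditioning, it suffices to prove that both sides have the same expectation when $t=0$ and $\eta$ is carried by a compact set disjoint from $\Sigma$.

*Step 1.* We first kill the process at a large rate on the interface. For $|x|\le\operatorname{diam}\Sigma$ and $\varepsilon\le1$,
$$|x||\nabla G_\varepsilon(x)|\le C(|x|+\varepsilon)^{2-d}\le C_\lambda G_\varepsilon(x).$$
So by (5) there is $\kappa_0$ such that $\int(D\nu)_\varepsilon d\nu\le\kappa_0\int G_\varepsilon*\nu\,d\nu$ for every finite positive measure $\nu$ on $\Sigma$.

Take $\kappa\ge\kappa_0$ and $\tau=\tau_N$ in Subsection 3.3. Since $\pi\ge0$, we get
$$\int\rho_\varepsilon\,d\nu\le\int G_\varepsilon*\eta\,d\nu.$$
By (9), $\|f\|_2^2\le\int(G*\eta)f\,d\sigma<\infty$. Therefore $\|f\|_2\le\|G*\eta\|_{L^2(\sigma)}$, uniformly in $N$.

*Step 2.* Lemma 1 now applies to $f$. By (4), $\|G_\varepsilon*\pi\|_{L^1(\sigma)}\le C\|\pi\|$. Passing to the weak limit in the formula for $\rho_{\varepsilon_k}$, we obtain
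$$\|(I-K+\kappa S)f-G*\eta\|_{L^1(\sigma)}\le C\|\pi\|\le C\,\mathbb Ee^{-\lambda\tau_N}.$$
As $N\to\infty$, $f$ increases and converges in $L^2(\sigma)$. So for $\tau=\infty$ and $\kappa\ge\kappa_0$,
$$\nu=\big((I-K+\kappa S)^{-1}G*\eta\big)\sigma,\qquad\rho=G*(\eta-\kappa\nu)+D\nu .$$

*Step 3.* Tested against $g$, the left-hand sides are Laplace transforms in $\kappa$ which converge for $\kappa>0$. They are therefore analytic on $(0,\infty)$. The operator $I-K+\kappa S$ is coercive for every $\kappa\ge0$, so its inverse is analytic on $[0,\infty)$. The two identities thus hold for all $\kappa>0$. For $g\geq0$ we let $\kappa\downarrow0$ by monotone convergence, and we obtain the averages of (7) with respect to $\eta$. ∎

## 4 Estimates on the local time

The $L^2$ bound on $f^x$ degenerates as $x$ approaches $\Sigma$. We now prove bounds that are uniform in $x$, in a setting that also covers regularised drifts.

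Let $\mu$ have growth and let $\lambda\ge1$. Let $\rho\in L^1(\mathbb R^d)$ and $f\in L^1(\mu)$ be nonnegative, put $\nu=f\mu$, and assume that
$$(\lambda-\tfrac12\Delta)\rho+\operatorname{div}(\beta\nu)=\delta_x,\qquad\rho_\varepsilon\to f\ \text{ in }L^2_{\rm loc}(\mathbb R^d\setminus\{x\},\mu). \tag{11}$$
In particular $\int\rho=1/\lambda$. Unless stated otherwise, the constants depend only on $d$, on $\sup M\mu$, and on the supremum and Lipschitz norms of $\beta$.

### 4.1 A reverse Hölder inequality

**Lemma 2.** *If $s\le\lambda^{-1/2}$ and $x\notin\bar B(y,4s)$, then*
$$\int_{B(y,s)}f^2d\mu\le Cs^{-d-1}\Big(\int_{B(y,4s)}\rho\Big)^2,\qquad\nu(B(y,s))\le\frac Cs\int_{B(y,4s)}\rho .$$

*Proof.* The second inequality follows from the first by Cauchy–Schwarz.

For $t\le\lambda^{-1/2}$, replace $\rho,f,\beta$ by their compositions with $z\mapsto z_0+tz$, and $\mu$ by $t^{-m}\mu(z_0+t\,\cdot)$. Away from the pole, (11) is preserved, with $\lambda t^2\le1$ in place of $\lambda$. The bounds on $\mu$ and $\beta$ do not increase. We first work in these units, with $B_j=B(0,j)$ and the pole outside $\bar B_3$. Norms of $f$ refer to $\mu$, and norms of $\rho$ to Lebesgue measure.

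*Step 1.* Let $\psi\in C_c^\infty(B_2)$, with $0\le\psi\le1$ and $\psi=1$ on $B_1$. For $\Lambda\ge1$,
$$(\Lambda-\tfrac12\Delta)(\psi\rho)=-\operatorname{div}(\beta\psi\nu)+(\beta\cdot\nabla\psi)\nu+\big((\Lambda-\lambda)\psi+\tfrac12\Delta\psi\big)\rho-\operatorname{div}(\rho\nabla\psi).$$
We convolve with $G^\Lambda_\varepsilon$ and integrate against $\psi\nu$. The left-hand side tends to $\int\psi^2f^2d\mu$, since $|(\psi\rho)_\varepsilon-\psi\rho_\varepsilon|\le C\varepsilon\rho_\varepsilon$. The first two terms on the right are controlled by (6). The last two involve kernels bounded by $C_\Lambda|z|^{-m}$.

By Schur's test on dyadic annuli, the kernel $|z|^{-m}\mathbf 1_{|z|\le a}$ maps $L^2(\mu)$ to $L^2(dy)$ with norm at most $C\sqrt a$. Therefore
$$\|f\|^2_{L^2(B_1)}\le C\Lambda^{-1/4}\|f\|^2_{L^2(B_2)}+C_\Lambda\|\rho\|_{L^2(B_2)}\|f\|_{L^2(B_2)}.$$

*Step 2.* For $a<1$, the function $\Gamma-\Gamma_a$ is nonnegative and supported in $\bar B(0,a)$, and its gradient is bounded by $C|z|^{-m}$. We convolve it with the inequality $-\frac12\Delta\rho\le-\operatorname{div}(\beta\nu)$. For almost every $z\in B_2$ this gives
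$$0\le\rho(z)\le\rho_a(z)+C\int_{|z-z'|\le a}|z-z'|^{-m}\nu(dz').$$
Hence $\|\rho\|_{L^2(B_2)}\le C\sqrt a\,\|f\|_{L^2(B_3)}+C_a\|\rho\|_{L^1(B_3)}$.

Choose $\Lambda$ large and then $a$ small, use Young's inequality, and return to the original units. For every $\delta>0$ we obtain
$$\int_{B(z,t)}f^2d\mu\le\delta\int_{B(z,3t)}f^2d\mu+C_\delta\,t^{-d-1}\Big(\int_{B(z,3t)}\rho\Big)^2, \tag{12}$$
provided that $t\le\lambda^{-1/2}$ and $x\notin\bar B(z,3t)$.

*Step 3.* Let $P$ be the supremum of $t^{d+1}\int_{B(z,t)}f^2d\mu$ over the balls with $B(z,4t)\subset B(y,4s)$. It is finite by (11). Cover such a ball $B(z,t)$ by a bounded number of balls $B(z_i,t/10)$ with $z_i\in B(z,t)$. The balls $B(z_i,3t/10)$ are among those defining $P$. So (12) gives
$$P\le C\delta P+C_\delta\Big(\int_{B(y,4s)}\rho\Big)^2,$$
and we conclude by taking $\delta$ small. ∎

### 4.2 A bound uniform in the starting point

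**Proposition 2.** *There is $\lambda_1$ such that (11) and $\lambda\ge\lambda_1$ imply $\|\nu\|\le C\lambda^{-1/2}$. If $\mu=\sigma$, then also $\sup_\varepsilon\int\rho_\varepsilon\,d\sigma\le C\lambda^{-1/2}$, with a constant that depends on $\Sigma$ as well.*

*Proof.* Take $x=0$, and put
$$r=\lambda^{-1/2},\qquad J=\int\frac{\rho(y)}{|y|\wedge r}\,dy.$$
Cover $\mathbb R^d\setminus\{0\}$ by Whitney balls $B_i=B(y_i,s_i)$ with $s_i=(|y_i|\wedge r)/20$, such that the balls $8B_i$ have bounded overlap. Lemma 2 and $\int\rho=r^2$ give
$$\|\nu\|\le CJ,\qquad\nu(|y|\ge r)\le Cr.$$

Write $\beta(0)=|\beta(0)|e$ with $|e|=1$. With $\psi$ as above and $0<\delta<r$, we test (11) against
$$\Phi(y)=\psi(y/r)\Big(\sqrt{|y|^2+\delta^2}+e\cdot y\Big).$$
Since $\Phi(0)\ge0$, we have
$$\frac12\int\rho\,\Delta\Phi\le\lambda\int\rho\,\Phi-\int\beta\cdot\nabla\Phi\,d\nu.$$
Everywhere, $|\Phi|\le Cr$, $|\nabla\Phi|\le C$ and $|\Delta\Phi|\le C/r$. On $B(0,r)$ we have $\Delta\Phi\ge m(|y|^2+\delta^2)^{-1/2}$. On this ball we also have $\beta(0)\cdot\nabla\Phi\ge0$, so that $\beta\cdot\nabla\Phi\ge-Cr$. Letting $\delta\to0$ gives $J\le Cr+Cr\|\nu\|$. As $\|\nu\|$ is finite and at most $CJ$, we get $\|\nu\|+J\le Cr$ for small $r$.

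Now let $\mu=\sigma$. Since $\sigma_\varepsilon\le C/\varepsilon$, the case $\varepsilon\ge r/40$ is immediate. Let $\varepsilon<r/40$. The balls with $s_i<2\varepsilon$ lie in $B(0,42\varepsilon)$, so together they contribute at most $C\varepsilon^{-1}\int_{B(0,43\varepsilon)}\rho\le CJ$.

For any other ball, the function $v=\rho-D(\mathbf 1_{2B_i}\nu)$ solves $(\lambda-\frac12\Delta)v=0$ in $2B_i$. Thus $|v|$ is subharmonic there, and by Lemma 2,
$$\sup_{\frac32B_i}|v|\le Cs_i^{-d}\Big(\int_{2B_i}\rho+s_i\nu(2B_i)\Big)\le Cs_i^{-d}\int_{8B_i}\rho.$$
Lemmas 1 and 2 then yield
$$\int_{B_i}\rho_\varepsilon\,d\sigma\le Cs_i^{m}\sup_{\frac32B_i}|v|+Cs_i^{m/2}\|f\|_{L^2(2B_i,\sigma)}\le\frac C{s_i}\int_{8B_i}\rho .$$
These terms sum to at most $CJ$. ∎

From now on we enlarge $\lambda_0$ so that it exceeds the value of $\lambda_1$ for $\mu=\sigma$.

### 4.3 Recognising the local time from the potentials

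We recall Khas'minskii's inequality. Let $V$ be continuous, adapted and nondecreasing on $[a,b]$, with $\mathbb E[V_b-V_s|\mathcal F_s]\le c$ for all $s\in[a,b]$. Then $\mathbb E(V_b-V_a)^p\le pc\,\mathbb E(V_b-V_a)^{p-1}$ for every integer $p\geq1$.

**Lemma 3.** *Let $\lambda_*\ge\lambda_0$. Suppose that $(X,W,L)$ satisfies (1), and satisfies (10) for all $t$, $g$ and $\lambda\ge\lambda_*$. Then it is a solution. Moreover, for $t\ge0$, $h\le1/\lambda_*$ and $\varepsilon>0$,*
$$\mathbb E[L_{t+h}-L_t|\mathcal F_t]\le C\sqrt h,\qquad\mathbb E[L^\varepsilon_{t+h}-L^\varepsilon_t|\mathcal F_t]\le C\sqrt h. \tag{13}$$

*Proof.* At a good time $t$, (10) shows that $\rho^{X_t}$ and $f^{X_t}$ are almost surely nonnegative. They satisfy (11) with $\mu=\sigma$. Proposition 2 with $\lambda=1/h$ gives (13) at good times. We obtain it at all times by approximation from the right and Fatou's lemma.

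To prove (2), let $0\le g\le1$ and $\lambda=\lambda_*$, and set
$$V^0_t=\int_0^te^{-\lambda s}g(X_s)\,dL_s,\qquad V^\varepsilon_t=\int_0^te^{-\lambda s}(g\sigma)_\varepsilon(X_s)\,ds.$$
At a good time $s$, as $\varepsilon\to0$,
$$\mathbb E[V^\varepsilon_\infty-V^\varepsilon_s|\mathcal F_s]=e^{-\lambda s}\int g\,\rho_\varepsilon^{X_s}d\sigma\longrightarrow e^{-\lambda s}\int gf^{X_s}d\sigma=\mathbb E[V^0_\infty-V^0_s|\mathcal F_s].$$
The convergence is almost sure, and it is bounded by Proposition 2.

Choose good times $t_0<\dots<t_n$ which cut $[0,t]$ into intervals of length at most $h$. By (13), Khas'minskii's inequality and the orthogonality of martingale increments,
$$\Big\|V^\varepsilon_t-\sum_{j<n}\mathbb E[V^\varepsilon_{t_{j+1}}-V^\varepsilon_{t_j}|\mathcal F_{t_j}]\Big\|_{L^2}\le C_th^{1/4}\qquad\text{for all }\varepsilon\ge0.$$
Each term of the sum converges in $L^2$ to the corresponding term for $V^0$. Letting $\varepsilon\to0$ and then $h\to0$, we get $V_t^\varepsilon\to V^0_t$ in $L^2$. An integration by parts removes the factor $e^{-\lambda s}$. ∎

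**Remark 1.** By Proposition 1, every solution satisfies (13) for $h\le1/\lambda_0$. The constants $C$ and $\lambda_0$ depend only on $\Sigma$ and on upper bounds for $\theta$ and for the norms of $\beta$. In particular they do not degenerate as $|q|$ approaches $1$.

## 5 Existence and uniqueness

### 5.1 Approximation by ordinary diffusions

**Lemma 4.** *Let $(X^k,W^k,L^k)$ satisfy (1) with $X_0^k=x$ and with fields $\beta_k$ converging uniformly to $\beta$. Assume that there are $C$ and $\lambda_*\ge\lambda_0$ with the following properties.*

- *Each $L^k$ satisfies the first bound in (13) for $h\le1/\lambda_*$.*
- *For $\lambda\ge\lambda_*$ and $g\in C_c^\infty$, the left-hand sides of (10) for the $k$-th process are, on $\{X_t^k\notin\Sigma\}$, functions of $X_t^k$. These functions converge locally uniformly off $\Sigma$ to those on the right-hand sides of (10).*

*Then the sequence is tight, and every limit point is a solution.*

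*Proof.* Khas'minskii's inequality gives $\mathbb E(L^k_{t+h}-L^k_t)^4\le Ch^2$, whence tightness. Let $(X,W,L)$ be a limit point, with its natural filtration. Then $W$ is a Brownian motion in this filtration. Equation (1) passes to the limit because the $L^k$ are nondecreasing.

Multiply the identities for the $k$-th process by $\chi(X_t^k)$, with $\chi\in C_c(\mathbb R^d\setminus\Sigma)$, and by a bounded continuous function of the path up to time $t$. The moment bounds allow us to pass to the limit in the expectations. This gives (10) for $g\in C_c^\infty$, and then for bounded Borel $g$ by a monotone class argument. Lemma 3 concludes. ∎

In dimension one, a regularised drift of total mass $a$ produces the skewness $\tanh a$ [13, 21]. The same correction is needed here, and it depends only on the normal component.

**Proposition 3.** *Suppose that $\operatorname{ess\,sup}|q|<1$. Put $w=\operatorname{artanh}(q)/q$, with $w=1$ where $q=0$. For $x\in\mathbb R^d$, let $Y^\varepsilon$ solve*
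$$dY^\varepsilon_t=dW_t+\beta(Y^\varepsilon_t)\,d\ell^\varepsilon_t,\qquad d\ell_t^\varepsilon=(w\sigma)_\varepsilon(Y_t^\varepsilon)\,dt,\qquad Y_0^\varepsilon=x,\quad\ell^\varepsilon_0=0.$$
*As $\varepsilon\to0$, the triples $(Y^\varepsilon,W,\ell^\varepsilon)$ are tight, and every limit point is a solution.*

*Proof.* We check the two hypotheses of Lemma 4.

*Step 1.* The measures $\mu^\varepsilon=(w\sigma)_\varepsilon\,dy$ have growth uniformly in $\varepsilon$. The drift of $Y^\varepsilon$ is bounded and Lipschitz. So its $\lambda$-potential density $\rho^{\varepsilon,z}$ from a point $z$ is continuous off $z$, by interior elliptic regularity. It satisfies (11) with $\mu=\mu^\varepsilon$ and $f=\rho^{\varepsilon,z}$. Proposition 2 and the Markov property give the first hypothesis.

For the second, let $z_\varepsilon\to z\notin\Sigma$ and put $\nu^\varepsilon=\rho^{\varepsilon,z_\varepsilon}\mu^\varepsilon$. Since
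$$\rho^{\varepsilon,z_\varepsilon}=G(\cdot-z_\varepsilon)+D\nu^\varepsilon,$$
it suffices to show that $\nu^\varepsilon\to f^z\sigma$ weakly, for all $\lambda$ above a threshold independent of $z$.

*Step 2.* Let $\mathbb H$ be the $L^2$ space of the measure $w(y)\sigma(dy)\,\phi(\xi)d\xi$. The image of this measure under $(y,\xi)\mapsto y+\varepsilon\xi$ is $\mu^\varepsilon$. For small $\varepsilon$, the function $F_\varepsilon(y,\xi)=\rho^{\varepsilon,z_\varepsilon}(y+\varepsilon\xi)$ belongs to $\mathbb H$. It solves $(I-Q_\varepsilon)F_\varepsilon=G(y+\varepsilon\xi-z_\varepsilon)$, where
$$Q_\varepsilon F(y,\xi)=\iint\beta(y'+\varepsilon\xi')\cdot\nabla G\big(y'-y+\varepsilon(\xi'-\xi)\big)F(y',\xi')\,w(y')\sigma(dy')\phi(\xi')d\xi' .$$

The operators $Q_\varepsilon$ are uniformly bounded. Indeed, where $|y-y'|>4\varepsilon$, we may replace the gradient by $\nabla G(y'-y)$ and use (F2). The error kernel $C\varepsilon|y-y'|^{-d}$ is handled by Schur's test. Where $|y-y'|\le4\varepsilon$, integrating the absolute value of the kernel in $\xi$ or in $\xi'$ gives at most $C\varepsilon^{-m}$, and Schur's test applies again.

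The same argument shows that replacing $\beta(y'+\varepsilon\xi')$ by $\beta(y')$ changes $Q_\varepsilon$ by $O(\varepsilon)$ in norm. After this replacement, a product $h(y)g(\xi)$ of bounded functions is mapped to
$$\int D(hw\sigma)\big(y+\varepsilon(\xi-\xi')\big)\,g(\xi')\phi(\xi')\,d\xi'.$$
Such products span a dense subspace of $\mathbb H$. By Lemma 1, $Q_\varepsilon$ therefore converges strongly to the operator
$$QF(y,\xi)=K(w\bar F)(y)+q(y)w(y)\int\operatorname{sgn}\big(\mathbf n(y)\cdot(\xi-\xi')\big)F(y,\xi')\phi(\xi')\,d\xi',$$
where $\bar F(y)=\int F(y,\xi)\phi(\xi)d\xi$.

The symmetrisation leading to (6) gives $\langle Q_\varepsilon F,F\rangle\le\frac12\|F\|^2$ for large $\lambda$, uniformly in $\varepsilon\le1$. Hence $(I-Q_\varepsilon)^{-1}\to(I-Q)^{-1}$ strongly. Thus $F_\varepsilon$ converges in $\mathbb H$ to the solution of $(I-Q)F=G(y-z)$.

*Step 3.* Put $f=G(\cdot-z)+K(w\bar F)$, and fix $y$. The equation shows that $F(y,\xi)$ depends on $\xi$ only through
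$$u=\int_{\mathbf n\cdot\xi'<\mathbf n\cdot\xi}\phi(\xi')\,d\xi',$$
which is uniform on $[0,1]$ under $\phi$. In this variable it reads
$$F(u)=f+qw\Big(\int_0^uF-\int_u^1F\Big).$$
Thus $F'=2qwF$, $F(1)+F(0)=2f$ and $F(1)-F(0)=2qw\bar F$. It follows that $qw\bar F=f\tanh(qw)=qf$. So $w\bar F=f$ where $q\neq0$, and this is immediate where $q=0$. Therefore $f=G(\cdot-z)+Kf$, that is, $f=f^z$. Finally, $\nu^\varepsilon\to w\bar F\sigma=f^z\sigma$ weakly. ∎

### 5.2 Continuity of the resolvent across the interface

**Proposition 4.** *Suppose that there is a solution from every $x\notin\Sigma$. Let $\lambda\ge\lambda_0$, and let $g$ be Borel with $|g|\le1$. Then $u(x)=\int g\rho^x\,dy$ extends to a Hölder continuous function on $\mathbb R^d$.*

*Proof.* Let $x,x'\notin\Sigma$ with $|x-x'|\le r$, where $r$ is small. Move $x$ to the origin, and rescale space by $r$ and time by $r^2$. Let $X$ be a solution from either point. By Remark 1, the moments of $L_4$ and of $\sup_{t\le4}|X_t|$ are bounded uniformly. Writing $\beta(0)=|\beta(0)|e$ with $|e|=1$, we have
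$$X_t=X_0+W_t+|\beta(0)|L_t\,e+\mathcal E_t,\qquad\mathbb E\sup_{t\le2}|\mathcal E_t|\le Cr.$$

*Step 1.* We steer both solutions into the same hole of $\Sigma$. By porosity there is $c\in(0,1/3)$ such that, for every $N$, some ball $B(z,3c)\subset B(Ne,1)$ is disjoint from $\Sigma$. Denote by $\perp$ the projection orthogonal to $e$, and consider the events
$$E_1=\big\{|(X_0+W_1-z)^\perp|\le c/4,\ \ |W_1|+|\beta(0)|L_1\le N-4\big\},$$
$$E_2=\Big\{\sup_{1\le t\le2}|(W_t-W_1)^\perp|\le c/4,\ \ e\cdot(W_2-W_1)\ge2N\Big\}.$$
Since $|(X_0-z)^\perp|\le2$, the first condition in $E_1$ has probability bounded below independently of $N$. We can therefore fix $N$ so that $\mathbb P(E_1)$ is bounded below. The event $E_2$ has positive probability and is independent of $\mathcal F_1$. So for small $r$, the event
$$E_1\cap E_2\cap\Big\{\sup_{t\le2}|\mathcal E_t|\le c/4\Big\}$$
has probability bounded below.

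On this event $e\cdot X_1<e\cdot z<e\cdot X_2$, because $L$ pushes only in the direction $e$. Also $|(X_t-z)^\perp|<c$ on $[1,2]$. So $X$ enters $B(z,c)$ before time $2$. It then moves as a Brownian motion until it leaves $B(z,3c)$. Consequently there is a constant $p>0$ such that, for $t\in[3,4]$, the law of $X_t$ dominates $p$ times the uniform law on $B(z,c)$. This holds for both starting points.

*Step 2.* Return to the original units. Let $\omega(s)$ be the supremum of $|u(y)-u(y')|$ over $y,y'\notin\Sigma$ with $|y-y'|\le s$. Since the complement of $\Sigma$ is dense, $\omega(s)\le(1+s/a)\,\omega(a)$ for all $s,a>0$.

Choose $t\in[3r^2,4r^2]$ which is good for both solutions $X$ and $X'$. By (10), $|u|\le1/\lambda$ and $|u(x)-\mathbb Eu(X_t)|\le2t$, and similarly for $x'$. By Step 1, we can couple $X_t$ and $X'_t$ so that they are equal with probability at least $p$. Under any coupling, $\mathbb E|X_t-X_t'|\le Cr$. Thus, for every $R>1$,
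$$\omega(r)\le(1-p+C/R)\,\omega(Rr)+16r^2.$$
We fix $R$ with $C/R\le p/2$ and iterate. This gives $\omega(r)\le Cr^\alpha$ for some $\alpha>0$. ∎

### 5.3 Proof of Theorem 1

*Existence.* Suppose that $|q|\le1$. Proposition 3 gives a solution from $x$ for each field $\beta_k=(1-1/k)\beta$. These solutions satisfy (13) uniformly in $k$, by Remark 1. By Proposition 1, their potentials are given by (7) with $K$ and $D$ multiplied by $1-1/k$. These potentials converge locally uniformly off $\Sigma$. Lemma 4 gives a solution for $\beta$.

*Uniqueness.* Let $X$ be any solution and $\tau$ a finite stopping time. Apply (10) to the shifted solution at good times decreasing to $0$, and use Proposition 4. We get
$$\mathbb E\Big[\int_0^\infty e^{-\lambda s}g(X_{\tau+s})\,ds\,\Big|\,\mathcal F_\tau\Big]=u(X_\tau),\qquad\lambda\ge\lambda_0,$$
whether or not $X_\tau$ belongs to $\Sigma$. For continuous $g$, Laplace inversion shows that $\mathbb E[g(X_{\tau+s})|\mathcal F_\tau]$ is a function of $X_\tau$ which does not depend on the solution. This determines the law of $X$ and gives the strong Markov property. By (2) and (1), $L$ and $W$ are functions of $X$.

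*Necessity.* Suppose that there is a solution from every $x\notin\Sigma$. By Proposition 1, $\rho^x\ge0$ and $f^x\ge0$. By Lemma 1 and (7), for $\sigma$-almost every $y$,
$$\rho^x(y+\varepsilon\zeta)\longrightarrow f^x(y)\big(1+q(y)\operatorname{sgn}(\zeta\cdot\mathbf n(y))\big)\quad\text{in }L^1(B(0,2)).$$
The limit is nonnegative, so $f^x=0$ almost everywhere on $F=\{|q|>1\}$.

Let $h=(I-K^*)^{-1}\mathbf 1_F$, where $K^*$ is the adjoint of $K$. Then $G*(h\sigma)(x)=\int_Ff^x\,d\sigma=0$ for all $x\notin\Sigma$, hence for Lebesgue-almost every $x$. Applying $\lambda-\frac12\Delta$ gives $h=0$. Therefore $\sigma(F)=0$. ∎

## 6 The necessity of rectifiability

In this section $\theta=1$, $\beta$ is constant, and $\Sigma$ is only assumed to be Ahlfors regular. We use Subsection 3.3 with $\lambda=\kappa=0$, stopping no later than the exit time $\tau_B$ from a ball $B$. All the measures are then compactly supported, and convolving (8) with $\Gamma$ gives
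$$\rho=\Gamma*(\eta-\pi)+c_dR_\beta\nu\quad\text{Lebesgue-almost everywhere}, \tag{14}$$
with $c_d>0$.

### 6.1 From a solution to a bounded Riesz transform

**Proposition 5.** *Let $B$ be a ball of radius $r$ centred on $\Sigma$, and let $0<\delta r\le\operatorname{diam}\Sigma$. Suppose that a solution starts in $B$, at distance at least $\delta r$ from $\Sigma$, and that $\mathbb EL_{\tau_B}\ge\delta r$. Then there is $F\subset\Sigma\cap\bar B$ with $\sigma(F)\ge cr^m$ such that $R_\beta$ has norm at most $C$ on $L^2(\sigma|_F)$. The constants depend only on $d,A,\beta,\delta$.*

*Proof.* By scaling we take $r=1/4$. Let $\tau=\tau_B\wedge\tau_N$, with $N$ so large that $\|\nu\|\ge\delta/8$, and write $\nu=f\sigma$.

*Step 1.* For $\varepsilon\le1/2$ we have $0\le\Gamma_\varepsilon\le\Gamma$ on $\bar B(0,1/2)$. So (14) gives
$$0\le\rho_\varepsilon\le C+c_d(R_\beta\nu)_\varepsilon\qquad\text{on }\Sigma\cap\bar B.$$
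By antisymmetry, $\int(R_\beta\nu)_\varepsilon\,d\nu=0$. Then (9) yields $\|f\|_2^2\le C\|\nu\|\le C\|f\|_2$. Consequently
$$\int M\nu\,d\nu\le C,\qquad R_\beta^\varepsilon\nu\ge-C(1+M\nu)\quad\text{on }\Sigma\cap\bar B,\ \text{for all }\varepsilon>0. \tag{15}$$
For $\varepsilon>1/2$ the second bound is trivial, since the truncated transform vanishes on $\bar B$.

*Step 2.* We let the truncation vary with the point, as in the suppression method of [20]. Let $\Psi$ be $1$-Lipschitz and bounded below by a positive constant. The set
$$\big\{(y,y'):|y-y'|>\tfrac12\max(\Psi(y),\Psi(y'))\big\}$$
is symmetric, so the $\nu\otimes\nu$ integral of the kernel over it is zero. This set contains $\{|y-y'|>\Psi(y)\}$ and is contained in $\{|y-y'|>\Psi(y)/2\}$. Therefore
$$\Big|\int R_\beta^{\Psi(y)}\nu(y)\,\nu(dy)\Big|\le C\int M\nu\,d\nu.$$
Together with the lower bound in (15), this gives
$$\int\big(R_\beta^{\Psi(y)}\nu(y)\big)^+\nu(dy)\le C, \tag{16}$$
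with $C$ independent of $\Psi$.

*Step 3.* Let $E$ be the set of $z\in\Sigma\cap\bar B$ such that
$$\Lambda^{-1}s^m\le\nu(B(z,s))\le\Lambda s^m\qquad\text{for all }s\le1.$$
The upper bound fails on a set of $\nu$-measure at most $C/\Lambda$, by (15). So does the lower bound, by Besicovitch's covering theorem and Ahlfors regularity. Fix $\Lambda$ so that $\nu(E)\ge\frac34\|\nu\|$. On $E$ we have $M\nu\le\Lambda$, and $c\le f\le C$ almost everywhere.

Let $t$ be large, and put $E_t=E\cap\{R_{\beta,*}\nu>t\}$. By (15), each $z\in E_t$ has a radius $\varepsilon(z)\le1/2$ with $R_\beta^{\varepsilon(z)}\nu(z)>t$. Vitali's lemma gives disjoint balls $B(z_i,2\varepsilon_i)$, with $z_i\in E_t$ and $\varepsilon_i=\varepsilon(z_i)$, such that the balls $B(z_i,10\varepsilon_i)$ cover $E_t$.

For a finite subfamily, put
$$\Psi(y)=\max\Big(\min_i\varepsilon_i,\ \max_i\,(2\varepsilon_i-|y-z_i|)\Big).$$
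On $B(z_i,\varepsilon_i)$ we have $\varepsilon_i\le\Psi\le2\varepsilon_i$. The size and smoothness of the kernel then give, on this ball,
$$R_\beta^{\Psi(y)}\nu(y)\ge R_\beta^{\varepsilon_i}\nu(z_i)-CM\nu(z_i)\ge t/2.$$
By (16), $\sum_i\nu(B(z_i,\varepsilon_i))\le C/t$ for every finite subfamily, hence for the whole family. Since $z_i\in E$, it follows that $\nu(E_t)\le C\Lambda^2/t$.

Fix $t$ so that $\nu(E\setminus E_t)\ge\frac12\|\nu\|$. By (F3), there is $F\subset E$ with $\nu(F)\ge c$ such that $R_\beta$ has norm at most $C$ on $L^2(\nu|_F)$. As $c\le f\le C$ on $F$, the same holds for $\sigma$. ∎

### 6.2 Proof of Theorem 2

Let $\beta$ be admissible. By porosity, each ball $B(y,r)$ contains a starting point at distance at least $cr$ from $\Sigma$. Proposition 5 applies in $B(y,2r)$, and (F4) shows that $R_\beta$ is bounded on $L^2(\sigma)$. Since $R_\beta$ is linear in $\beta$, (F5) shows that assertion 3 implies assertion 1. It also shows that one admissible $\beta\neq0$ is enough when $d=2$. Clearly assertion 2 implies assertion 3.

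It remains to deduce assertion 2 from assertion 1. Let $|\beta|\le1$, and take the solution from $x\in B(y,r)$ given by Theorem 1. Rescale so that $r=1$, and let $\tau$ be the exit time from $B=B(y,2)$. We may assume that $\|\nu\|=\mathbb EL_\tau$ is finite. Itô's formula for $|X|^2$ then gives $\mathbb E\tau<\infty$.

By (13), the variables $L_t^\varepsilon$ are bounded in $L^2$ for each $t$. Moreover, for a fixed small $h$,
$$\mathbb E[L^\varepsilon_\tau-L^\varepsilon_{\tau\wedge jh}]\le C\sum_{i\ge j}\mathbb P(\tau>ih),$$
which tends to $0$ as $j\to\infty$, uniformly in $\varepsilon$. Hence $\int\rho_\varepsilon\,d\sigma=\mathbb EL_\tau^\varepsilon\to\|\nu\|$.

For $z\in B(y,3/2)$, let $H_z$ be the harmonic function in $B$ with boundary values $\Gamma(\cdot-z)$. Its gradient is uniformly bounded on $\bar B$, so by Itô's formula
$$\Gamma*\pi(z)=\mathbb EH_z(X_\tau)\le H_z(x)+C\|\nu\|.$$
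The Green function $\Gamma(x-z)-H_z(x)$ of the ball is at least $c$. So (14) gives
$$\rho\ge c-C\|\nu\|+c_dR_\beta\nu\qquad\text{on }B(y,3/2).$$
By (F1) and (F2), $R_{\beta,*}\nu+M\nu\le C\|\nu\|$ on at least half of $\Sigma\cap B(y,1)$, in $\sigma$-measure. On this set $\rho_\varepsilon\ge c-C\|\nu\|$ for $\varepsilon<1/2$. Integrating and letting $\varepsilon\to0$, we get $\|\nu\|\ge c'-C\|\nu\|$, with constants independent of $x,y,r$. This is the required lower bound. ∎

### 6.3 Proof of Theorem 3

Suppose that a solution exists for the vector $\beta$. We first note that $L$ cannot vanish identically. Otherwise $X$ would be a Brownian motion. The variables $L_1^\varepsilon$ would then be bounded in $L^2$, with $\liminf_{\varepsilon\to0}\mathbb EL_1^\varepsilon>0$, which contradicts (2).

So there is a good time $t$ with $\mathbb P(L_\infty>L_t)>0$. Shift at $t$, condition $X_t$ to lie in a suitable compact set disjoint from $\Sigma$, and take a large ball $B$. Proposition 5 applies for some $\delta>0$. It gives a set $F$ with $\sigma(F)>0$ such that $R_\beta$ is bounded on $L^2(\sigma|_F)$. If $d=2$ and $\beta\ne0$, then $F$ is rectifiable by (F5), which is a contradiction.

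In any dimension, consider the linear subspaces
$$V(y)=\{b\in\mathbb R^d:R_{b,*}\sigma(y)<\infty\}.$$
By (F1), $\beta\in V(y)$ for $\sigma$-almost every $y\in F$. So every vector for which a solution exists belongs to
$$\mathcal B=\big\{b:\sigma\{y:b\in V(y)\}>0\big\}.$$

Suppose that $V(y)=\mathbb R^d$ on a set of positive measure. We apply (F3) to $\sigma$ once for each coordinate, with nested sets. This gives a set of positive measure on which all the $R_b$ are bounded. By (F5) this set is rectifiable, which is impossible. Hence $V(y)$ is a proper subspace for $\sigma$-almost every $y$. By Fubini's theorem, $\mathcal B$ is Lebesgue-null. ∎

## 7 Discussion and concluding remarks

### 7.1 An open problem: the exceptional directions

When $d\ge3$, Theorem 3 leaves out a null set of vectors, and we do not expect this set to be trivial in general. Consider the product of the four-corner Cantor set with a segment, and a vector $\beta$ parallel to the segment. The push does not affect the first two coordinates, so the fractal structure should be no obstacle. We do not know whether every exceptional direction arises in a similar way, as a tangent to a family of curves meeting $\Sigma$ in sets of positive length.

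### 7.2 Concluding remarks

By uniqueness, the ordinary diffusions of Proposition 3 converge in law to the solution of (1). Together with (7), this gives both an approximation of the process and a formula for its resolvent. We have not obtained a rate of convergence, nor an exact algorithm in the manner of [8].

Our results concern uniqueness in law only. They allow a measurable intensity $\theta$, but the field $\beta$ must be Lipschitz. This is essential in Step 1 of Proposition 1, where killing absorbs the commutator in (5). In particular, the normal field of a surface that is less regular than $C^{1,1}$ is not covered. It would be interesting to know whether uniqueness among all solutions persists for fields that are merely continuous.
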